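\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Trace}{\operatorname{Trace}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
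\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\hE}{\widehat{\mathsf E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Every reductive group is an $\ell$-adic motivic Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reductive group, connected or not, is the $\ell$-adic monodromy group of a Galois representation occurring in the cohomology of smooth projective varieties over a CM field. It follows from the construction that every compact Lie group is a Sato--Tate group. We also determine which connected groups occur over a given number field that contains a CM field; the only obstruction is a bound on the dimension of the center. One ingredient is a family of motives over $\Q$ with group $F_4$, which we obtain from an explicit cusp form on an outer form of $E_6$ over $\F_q(t)$.
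\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an elliptic curve over a number field, the Zariski closure of the image of Galois on the $\ell$-adic Tate module is $\GL_2$, a maximal torus, or the normalizer of a maximal torus. The same construction attaches to any pure motive its \emph{$\ell$-adic motivic Galois group}, which is expected to agree with the motivic Galois group and to govern the distribution of Frobenius classes. After semisimplification this group is reductive. Serre \cite[\S8.8]{Ser94} asked whether $G_2$ or $E_8$ can occur, and one may ask the same of any reductive group.

So far the question has been studied one simple group at a time. Dettweiler and Reiter \cite{DR10} realized $G_2$, and Yun \cite{Yun14} realized $E_8$ and the adjoint form of $E_7$, using rigid local systems. Boxer, Calegari, Emerton, Levin, Madapusi Pera, and Patrikis \cite{BCE19} realized the simply connected form of $E_6$ over every CM field by combining deformation theory with potential automorphy, and noted that their method also applies to $G_2$ and $E_7$. Tang \cite{Tan20} treated certain spin groups in this way, and Kr\"amer, Litt, and Maculan \cite{KLM26} found families of type $E_6$ coming from cubic threefolds. Deformation theory alone gives representations with dense image in many more groups \cite{Pat16,FKP21}, but does not show that they come from varieties.

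In this paper, we answer the question for all groups. We show that for every prime $\ell$ and every reductive group $G$ over $\Ql$, there is a CM field over which $G$ is an $\ell$-adic motivic Galois group (Theorem~\ref{thm:main}). There is no restriction on the isogeny type, on the center, or on the component group. The latter may act by outer automorphisms, triality included, and need not split off. For connected $G$ we can also prescribe the base field: if $K$ is a number field that contains a CM field, and $K_0$ is the largest one, then $G$ occurs over $K$ if and only if its center has dimension at most $1+\frac12[K_0:\Q]$ (Theorem~\ref{thm:connected}). For instance, every connected semisimple group occurs over $\Q(i)$.

The problem reduces to simply connected groups and tori, equipped with an action of a finite group; see Table~\ref{table:cases}. For groups with minuscule representations we follow the strategy of \cite{BCE19}, which is to lift a residual representation with values in the normalizer of a torus and then prove it potentially automorphic. We use the lifting theorem of Fakhruddin, Khare, and Patrikis \cite{FKP21}. The new points are a construction of the residual representation and a comparison of different primes, both of which are uniform in the type and compatible with outer automorphisms.

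\begin{table}[ht]
\caption{The constituents of a reductive group and their realizations.}\label{table:cases}
\begin{tabular}{lll}
Type & Construction & Section\\ \hline
tori & Hecke characters & \S\ref{sec:motivic}\\
$A_n,B_n,C_n,D_n,E_6,E_7$ & deformation of an Artin representation & \S\ref{sec:minuscule}\\
$G_2,E_8$ & Yun's families & \S\ref{sec:families}\\
$F_4$ & a cusp form on an outer form of $E_6$ & \S\ref{sec:families}\\ \hline
\end{tabular}
\end{table}

That strategy is not available for $F_4$, which has no nontrivial representation with distinct weights. Yun has announced a realization of $F_4$ over $\Q$, described in \cite{Yun22} as unpublished. One can also apply to the rigid local systems of Guralnick, L\"ubeck, and Yu \cite{GLY16} a theorem of F\ae rgeman \cite{Fae24}, whose proof invokes results deferred to later papers. We give an independent construction. Its level structure comes from the Chevalley involution, as in \cite{Yun14}, but we work with functions in place of Hecke eigensheaves.

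\section{Motivic homomorphisms}\label{sec:motivic}

We write $\Gal_K$ for the absolute Galois group of a field $K$. CM fields are totally imaginary. Homomorphisms from profinite groups are continuous, and we identify a group over $\Ql$ with its group of points. A homomorphism into such a group is \emph{dense} if its image is Zariski dense.

Let $K$ be a number field. As in \cite{Yun14}, we work with $\ell$-adic realizations. A representation of $\Gal_K$ over $\Ql$ is \emph{motivic} if each of its irreducible constituents is a subquotient of some $H^i(X_{\overline K},\Ql)(j)$, with $X$ smooth and projective over $K$. This class is stable under subquotients, extensions, tensor products, duals, restriction, and induction. By resolution of singularities it contains the compactly supported cohomology of every variety.

A homomorphism $\rho\colon\Gal_K\to G$ is \emph{motivic} if $r\circ\rho$ is motivic for every representation $r$ of $G$. By the above, it suffices to check this for one faithful $r$, and on an open subgroup of $\Gal_K$. We say that $G$ is an \emph{$\ell$-adic motivic Galois group over $K$} if there is a dense motivic homomorphism $\Gal_K\to G$.

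We recall the case of tori \cite{Ser68,Sch88}. The motivic characters of $\Gal_K$ are those attached to algebraic Hecke characters. A tuple of $m$ such characters is dense in $\Gm^m$ if and only if their infinity types are linearly independent. If $K$ is a CM field, the infinity types span the space of vectors $(n_\tau)_{\tau\colon K\to\C}$ with $n_\tau+n_{\bar\tau}$ independent of $\tau$, which has dimension $1+\frac12[K:\Q]$. If $K$ contains a CM field, all infinity types come from the largest one.

In \S\ref{sec:minuscule} and \S\ref{sec:reductive} we use the following notation.
\begin{enumerate}
\item[$(*)$] $L/F$ is a Galois extension of totally real number fields with group $\Gamma$, and $K/F$ is a totally imaginary quadratic extension.
\end{enumerate}
A homomorphism from $\Gal_K$ to a semidirect product $H\rtimes\Gamma$ is \emph{over $\Gamma$} if it lifts the natural map to $\Gamma=\Gal(KL/K)$.

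\section{Groups with minuscule representations}\label{sec:minuscule}

Assume $(*)$. Let $D$ be a split, pinned, simply connected semisimple group with no factor of type $G_2$, $F_4$, or $E_8$, and let $\Gamma$ act on $D$ by pinned automorphisms. Let $T$ be the maximal torus and $W$ the Weyl group. Let $\mathcal R$ be the set of nontrivial minuscule representations of the simple factors of $D$. Their sum is faithful.

\begin{proposition}\label{prop:minuscule}
For every prime $\ell$ there is a dense motivic homomorphism $\Gal_{KL}\to D(\Ql)$ whose projection to $D^{\ad}$ extends to a homomorphism $\Gal_K\to D^{\ad}\rtimes\Gamma$ over $\Gamma$.
\end{proposition}

Let $\theta$ be the Chevalley involution, which sends the generators $e_i,f_i$ of the pinning to $-f_i,-e_i$. It inverts $T$ and commutes with $\Gamma$. We put
\[
\widetilde D:=D\rtimes(\Gamma\times\langle\theta\rangle),
\]
and identify $\Gamma\times\langle\theta\rangle$ with $\Gal(KL/F)$ so that $\theta$ is complex conjugation.

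\subsection{An Artin representation}

\begin{lemma}\label{lem:artin}
There is a homomorphism $\rho_0\colon\Gal_F\to\widetilde D(\overline\Z)$ with finite image normalizing $T$, which lifts the map to $\Gal(KL/F)$ and has the following properties.
\begin{enumerate}
\item Every complex conjugation maps to a conjugate of $\theta$.
\item For $r\in\mathcal R$, the representation $r\circ\rho_0$ of $\Gal_{KL}$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $C:=D^\theta$ is connected, because $D$ is simply connected, and $C(\R)$ is a maximal compact subgroup of $D(\R)$. Let $\mathfrak p\subset\Lie D$ be the $(-1)$-eigenspace of $\theta$; it contains $\mathfrak t:=\Lie T$. The normalizer $W'$ of $\mathfrak t$ in $C$ is the Tits group, a constant finite group which is an extension of $W$ by $T[2]$. The map
\[
C\times\mathfrak t\longrightarrow\mathfrak p,\qquad (c,X)\longmapsto\operatorname{Ad}(c)X,
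\]
is $\Gamma$-equivariant, and is a $W'$-torsor over the regular semisimple locus \cite{KR71}.

Let $\Gamma$ act diagonally on $\mathfrak p\otimes_\Q L$. The invariants form an $F$-structure $\mathfrak p'$ of this vector space. The function field of $(C\times\mathfrak t)_L$ is then Galois over the rational function field $F(\mathfrak p')$, with group $W'\rtimes\Gamma$. By Hilbert's irreducibility theorem, the fiber over some regular semisimple $X\in\mathfrak p'$ is a field $L_1\supset L$ with $\Gal(L_1/F)=W'\rtimes\Gamma$. Every element of $\mathfrak p(\R)$ is conjugate under $C(\R)$ to an element of $\mathfrak t(\R)$. So the torsor has a real point above each real place of $L$, and $L_1$ is totally real.

As $\theta$ commutes with $W'$, we obtain an embedding of $\Gal(KL_1/F)=(W'\rtimes\Gamma)\times\langle\theta\rangle$ in $\widetilde D(\Z)$. Choose an odd prime $n$ such that the weights of each $r\in\mathcal R$ are distinct on $T[n]$. A split embedding problem with abelian kernel has a surjective solution \cite[\S16.4]{FJ08}, so we may lift to a surjection
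\[
\Gal_F\longrightarrow T[n]\rtimes\Gal(KL_1/F)\subset\widetilde D(\overline\Z).
\]
A complex conjugation maps to $a\theta$ with $a\in T[n]$, which is conjugate to $\theta$ because $n$ is odd. The image of $\Gal_{KL}$ is $T[n]\,W'$. It is irreducible in $r$, since $T[n]$ separates the weight lines and $W'$ permutes them transitively.
\end{proof}

\subsection{Lifting and potential automorphy}\label{sec:lifting}

We use the following case of \cite[Theorem A]{FKP21}. Let $p$ be a prime that is large in terms of $\widetilde D$ and unramified in $KL$, and let $\bar\rho\colon\Gal_F\to\widetilde D(\overline\F_p)$ lift the map to $\Gal(KL/F)$. Suppose that complex conjugations map to conjugates of $\theta$, and that $\bar\rho(\Gal_{KL(\zeta_p)})$ lies in no proper parabolic subgroup. Let $S$ be a finite set of finite places containing the ramified ones and those above $p$. Suppose given lifts $\rho_v$ of $\bar\rho|_{\Gal_{F_v}}$ for $v\in S$, which are de Rham with regular Hodge--Tate cocharacters for $v\mid p$. Then $\bar\rho$ has a dense lift $\rho\colon\Gal_F\to\widetilde D(\Qp)$, ramified at finitely many places. One can arrange that for $v\in S$ a conjugate of $\rho|_{\Gal_{F_v}}$ is as close as desired to $\rho_v$, and that for $v\mid p$ it lies on a prescribed component through $\rho_v$ of the space of lifts with the same Hodge type and inertial type.

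Take $\bar\rho$ to be the reduction of $\rho_0$. We choose $p$ unramified in the number field cut out by $\rho_0$, larger than the order of the image, and larger than $2(\dim r+1)$ for all $r\in\mathcal R$. Then each $r\circ\bar\rho$ is irreducible on $\Gal_{KL(\zeta_p)}$, which implies the condition on parabolic subgroups. At the ramified places we take $\rho_v$ to be the restriction of $\rho_0$.

Let $v\mid p$. Let $g:=\rho_0(\Frob_v)$ have order $e$, and let $F_{v,e}$ be the unramified extension of $F_v$ of degree $e$. Choose a crystalline character $\chi$ of $\Gal_{F_{v,e}}$ with Hodge--Tate weight $a$ at one extension of each embedding $F_v\to\Qp$, and weight $0$ at the other extensions. A product of Lubin--Tate characters will do; after raising it to a power, we may assume that $a\geq2$ and that $\chi$ is residually trivial. Let $\lambda\in X_*(T)$ separate the weights of each $r\in\mathcal R$. Let $\rho_v$ be the composite
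\[
\Gal_{F_v}\xrightarrow{\ \operatorname{Ind}\chi\ }\Gm^{\,e}\rtimes\Z/e\Z\longrightarrow\widetilde D,
\]
in which the second map is given by the cocharacters $g^j\lambda g^{-j}$ and sends the generator of $\Z/e\Z$ to $g$. This is a crystalline lift of $\bar\rho$. Its Hodge--Tate cocharacters are among the $a$-th powers of the $g^j\lambda g^{-j}$. These separate the weights of each $r$, since $g$ permutes $\mathcal R$, and in particular they are regular. The crystalline lifts form a union of components \cite{BG19}, and we prescribe one of these.

Finally, add to $S$ two places $v_1,v_2$ of different residue characteristics that split completely in $F(\zeta_p)$ and in the field cut out by $\rho_0$. At such a place, of norm $q$, let $\rho_v$ be the composite of a principal $\SL_2\to D$ with the tame representation that sends a Frobenius element and a generator of inertia to
\[
\begin{pmatrix}q^{1/2}&0\\0&q^{-1/2}\end{pmatrix},\qquad\begin{pmatrix}1&p\\0&1\end{pmatrix},\qquad\text{where }q^{1/2}\equiv1\bmod p.
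\]
Let $\rho$ be the resulting global lift. At $v_1$ and $v_2$ a generator of inertia maps to a quasi-unipotent element close to a regular unipotent one. If the approximation is close enough, this element is regular unipotent.

Fix $r\in\mathcal R$ and consider $r\circ\rho$ on $\Gal_{KL}$. It has distinct Hodge--Tate weights. At a place above $p$, its restriction to $\Gal_{F_{v,e}}$ lies on the same component of the crystalline lifting ring as $r\circ\rho_v$, which is a sum of characters. Thus it is potentially diagonalizable. The contravariant form on $r$ is symmetric and nondegenerate, and satisfies
\[
\langle r(d)x,\,r(\theta d)y\rangle=\langle x,y\rangle\qquad(d\in D).
\]
Since $p$ is odd, $\rho$ sends complex conjugations to $D$-conjugates of $\theta$. Hence $r\circ\rho$ is conjugate self-dual and totally odd in the sense of \cite[\S2.1]{BLGGT14}.

These properties, together with residual irreducibility over $KL(\zeta_p)$ and the bound on $p$, are the hypotheses of \cite[Theorems C and 5.5.1]{BLGGT14}. We conclude that $r\circ\rho$ belongs to a strictly compatible system of semisimple representations of $\Gal_{KL}$, and that over a finite CM extension this system is attached to a regular algebraic conjugate self-dual cuspidal representation. The weight of the latter is regular, because $a\geq2$. By \cite[\S\S6--7]{Shi11}, after a further finite extension and a twist by an algebraic Hecke character, each member of the system occurs in the cohomology of an abelian scheme over a compact unitary Shimura variety. So every member of the system is motivic.

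\subsection{Changing the prime}

Choose a common coefficient field for these systems, and embed it in $\Ql$. Let $V_r$ be the resulting member of the system attached to $r$, and let $H$ be the Zariski closure of the image of $\Gal_{KL}$ in $\prod_r\GL(V_r)$.

\begin{lemma}\label{lem:change}
There is an isomorphism $H\simeq D$ under which $V_r$ corresponds to $r$ for all $r\in\mathcal R$.
\end{lemma}

\begin{proof}
By theorems of Serre, the component group and the formal character of a semisimple compatible system do not depend on the prime; see \cite[\S6]{LP92} and \cite[\S5.3]{BLGGT14}. Apply this to a sum of the $V_r$ with rapidly growing multiplicities. We find that $H$ is connected and reductive, and that we may identify a maximal torus of $H$ with $T$ so that $V_r$ and $r$ have the same weights.

Let $\Phi_H$ and $\Phi_D$ be the two sets of roots. One checks in each type that an automorphism of $X^*(T)$ which preserves the set of weights of each $r$ belongs to $W$. So the reflection in a root $\beta\in\Phi_H$ is the reflection in some $\alpha\in\Phi_D$. Choose a weight $\omega$ of some $r$ with $\langle\omega,\alpha^\vee\rangle=1$. The weights of $r$ lie on a sphere, so the only ones on the line $\omega+\Q\alpha$ are $\omega$ and $\omega-\alpha$. As $\beta$-strings of weights are unbroken, $\beta=\pm\alpha$. Thus $\Phi_H\subset\Phi_D$, with the same coroots.

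Give $X_*(T)$ the $W$-invariant norm $\|x\|^2:=\sum_r\sum_\omega\langle\omega,x\rangle^2$, where $\omega$ runs over the weights of $r$. Let $h_D$ and $h_H$ be the sums of the positive coroots, for compatible choices of positive roots. We have
\[
\|h_D\|^2=\sum_{\alpha\in\Phi_D^+}\|\alpha^\vee\|^2\operatorname{ht}_D(\alpha),
\]
and similarly for $H$. Since $\operatorname{ht}_H\leq\operatorname{ht}_D$, it follows that $\|h_H\|<\|h_D\|$ unless $\Phi_H=\Phi_D$.

One of $v_1,v_2$ is prime to $\ell$. By strict compatibility, the monodromy operator $N\in\Lie H$ at a place above it has the same Jordan blocks on $V_r$ as a regular nilpotent element of $\Lie D$ has on $r$. Hence the neutral element $h\in X_*(T)$ of an $\mathfrak{sl}_2$-triple for a conjugate of $N$ satisfies $\|h\|=\|h_D\|$. We may take $h$ dominant for $H$. Its values on simple roots then lie in $\{0,1,2\}$, so $h_H-h$ is dominant and $\|h\|\leq\|h_H\|$. Therefore $\Phi_H=\Phi_D$, and the root data agree.
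\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:minuscule}]
Lemma~\ref{lem:change} gives a dense motivic homomorphism $\rho'\colon\Gal_{KL}\to D(\Ql)$. Let $g\in\Gal_K$ have image $\gamma\in\Gamma$. The homomorphisms $x\mapsto\rho'(gxg^{-1})$ and $\gamma\circ\rho'$ have isomorphic composites with each $r$. Indeed this holds for $\rho$, and it passes to $\rho'$ by the Chebotarev density theorem. Being dense, they differ by a unique automorphism of $D$. This automorphism fixes every $r\in\mathcal R$, so it is an element $a(g)$ of $D^{\ad}$. The map $g\mapsto a(g)\gamma$ is the required extension.
\end{proof}

\section{The groups $G_2$, $F_4$, and $E_8$}\label{sec:families}

\begin{proposition}\label{prop:families}
Let $D$ be of type $G_2$, $F_4$, or $E_8$, and let $\ell$ be a prime. There are a nonempty open subset $U\subset\A^1_\Q$ and a homomorphism $\pi_1(U)\to D(\Ql)$ which is dense on $\pi_1(U_{\Qbar})$ and whose specialization at every closed point is motivic.
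\end{proposition}

For $G_2$ and $E_8$ this is due to Yun \cite[\S4]{Yun14}. The rest of this section treats $F_4$.

\subsection{An outer form of $E_6$}

Let $\sE$ be the split pinned adjoint group of type $E_6$, with maximal torus $T$, Weyl group $W$, and opposite Borel subgroups $B^\pm$. Let $\theta$ be its Chevalley involution and $\sigma$ its nontrivial pinned automorphism. They commute, and both are outer. Let $\varrho\in X^*(T)$ be the half sum of the positive roots, which we also view as a cocharacter of the simply connected dual group $\hE$.

Let $k=\F_q$ have large characteristic $p\neq\ell$, and let $\A$ be the ring of ad\`eles of $k(z)$. Let $\Theta$ be the involution of $\sE(k(z))$ and of $\sE(\A)$ that combines $\theta$ with $z\mapsto1/z$. The fixed points of $\Theta$ are the rational and adelic points of an outer form $\sG$ of $\sE$ over $k(t)$, where $t=z+1/z$. It is quasi-split, since $\theta$ preserves a Borel subgroup over $k$. The extension $k(z)/k(t)$ ramifies at $t=\pm2$, and the place $t=\infty$ splits into $z=0$ and $z=\infty$. Put
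\[
\cK:=I^+\times I^-\times\prod_{x\neq0,\infty}\sE(\mathcal O_x)\subset\sE(\A),
\]
where $I^+$ and $I^-$ are the Iwahori subgroups at $0$ and $\infty$ defined by $B^+$ and $B^-$. We study functions on
\[
\mathcal X:=\sE(k(z))^\Theta\backslash\sE(\A)^\Theta/\cK^\Theta.
\]

The Birkhoff decomposition identifies $\sE(k(z))\backslash\sE(\A)/\cK$ with $X_*(T)\rtimes W$; we write $w(g)$ for the class of $g$. The stabilizer in $\sE(k(z))$ of any point of $\sE(\A)/\cK$ is an extension of $T(k)$ by a finite $p$-group. The involution $\Theta$ acts trivially on $X_*(T)\rtimes W$ and exchanges $0$ and $\infty$, so $w(\Theta g)=w(g)^{-1}$. Hence $w(g)^2=1$ for $g\in\mathcal X$. We call $g$ \emph{generic} if $w(g)=1$.

For an affine simple reflection $s$, let $P_s\supset I^+$ be the corresponding parahoric subgroup. The \emph{$s$-panel} of $g\in\sE(\A)^\Theta$ consists of the $q+1$ elements $g\cdot(h,\Theta h)$ with $h\in P_s/I^+$, the pair being placed at $(0,\infty)$. Let $\cA$ be the space of finitely supported functions $\mathcal X\to\Ql$ whose sum over every panel is zero.

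\subsection{A cusp form}

The next lemma uses Springer's description \cite{Spr85} of the orbits of a symmetric subgroup by involutions, in an affine setting.

\begin{lemma}\label{lem:support}
Every $f\in\cA$ is supported on generic points.
\end{lemma}

\begin{proof}
An element of order $2$ in $X_*(T)\rtimes W$ is not a translation, so it has infinitely many conjugates under the affine Weyl group. It therefore suffices to show that the finite set $w(\operatorname{supp}f)$ is stable under conjugation by each $s$. Suppose that $f(g)\neq0$ and that $w:=w(g)$ does not commute with $s$.

Let $\cK'$ be obtained from $\cK$ by replacing $I^+\times I^-$ with $P_s\times\Theta P_s$, and put $Y:=g\cK'/\cK\simeq\PP^1(k)\times\PP^1(k)$. The involution $\Theta$ exchanges the two factors, and its fixed points form the $s$-panel of $g$. On $Y$ the function $w(\cdot)$ takes the four distinct values $w,sw,ws,sws$. In each row and each column it takes two values, and it takes the longer one exactly once. So the longest of the four values occurs at a single point $y_0$, which is fixed by $\Theta$. The shortest occurs on the set $Y'$ of the $q^2$ points outside the row and column of $y_0$.

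The level sets of $w(\cdot)$ are the orbits of $A:=\sE(k(z))\cap g\cK'g^{-1}$. This group fixes $y_0$, so it has a normal Sylow $p$-subgroup $A_p$. Since $\#Y'$ is a power of $p$, the group $A_p$ is transitive on $Y'$. As $p$ is odd, Glauberman's lemma on coprime actions shows that $A_p^\Theta$ is transitive on the $q$ points of $Y'^\Theta$. Thus $f$ has a constant value $c$ on these points, and $f(y_0)=-qc$. It follows that $f$ is nonzero on the whole panel, on which $w(\cdot)$ takes the values $w$ and $sws$.
\end{proof}

A generic point has the form $g=\gamma\kappa$ with $\gamma\in\sE(k(z))$ and $\kappa\in\cK$. Put
\[
\delta(g):=\Theta(\gamma)^{-1}\gamma=\Theta(\kappa)\kappa^{-1}\in\sE(k(z))\cap\cK=T(k).
\]
Replacing $\gamma$ by $\gamma a$ with $a\in T(k)$ multiplies $\delta(g)$ by $a^2$. If $\gamma\kappa$ and $\gamma'\kappa'$ give the same element of $T(k)$, then $\gamma'\gamma^{-1}$ and $\kappa^{-1}\kappa'$ are fixed by $\Theta$. So $\delta$ embeds the set of generic points of $\mathcal X$ in $T(k)/T(k)^2$. Let $\varepsilon$ be the quadratic character of $k^\times$, extended by $\varepsilon(0)=0$.

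\begin{lemma}\label{lem:line}
The space $\cA$ is one-dimensional. It is spanned by the function $f$ that equals $\varepsilon(\varrho(\delta(g)))$ at generic points and vanishes elsewhere.
\end{lemma}

\begin{proof}
Let $g=\gamma\kappa$ be generic, with invariant $\delta$. Changing $g$ by $\cK^\Theta$, we may assume that $\kappa$ has component $1$ at $z=0$. Let $\alpha$ be the gradient of the affine root of $s$, which is a simple root or the lowest root, and let $\varphi_s\colon\SL_2(k)\to\sE(k[z^{\pm1}])$ be the associated homomorphism. We have $\Theta\varphi_s(m)=\varphi_s({}^tm^{-1})$.

The points of the $s$-panel are given by $h=\varphi_s(m)$, and are indexed by the first column $(x:y)$ of $m$. Passing to such a point replaces $\delta$ with $\Theta(h)^{-1}\delta h=\delta\varphi_s(m')$, where the upper left entry of $m'$ is
\[
Q(x,y):=x^2+\alpha(\delta)^{-1}y^2.
\]
If $Q(x,y)=0$, the point has class $s$. Otherwise $m'$ has a Gauss decomposition, and the point is generic with invariant $\delta\,\alpha^\vee(Q(x,y))$.

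The form $Q$ is nondegenerate, so $\sum_{(x:y)}\varepsilon(Q(x,y))=0$: it takes nonzero square and nonsquare values equally often. Hence a function supported on generic points lies in $\cA$ if and only if it changes sign whenever $\delta$ is multiplied by $\alpha^\vee(u)$, with $u$ a nonsquare and $\alpha$ one of the seven gradients. The simple coroots generate a subgroup of index $3$ in $X_*(T)$, so these conditions determine the function up to a scalar. The function $f$ satisfies them, because $\langle\varrho,\alpha^\vee\rangle$ is $1$ or $-11$. We conclude by Lemma~\ref{lem:support}.
\end{proof}

The spherical Hecke operators at the places $t\neq\pm2,\infty$ preserve $\cA$, so $f$ is an eigenfunction. It is cuspidal: its constant terms vanish deep in the cusp, since $f$ has finite support, and they are finite under translation by the split center of the Levi subgroup at an unramified place, so they vanish identically.

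Fix an isomorphism $\Ql\simeq\C$. The projections of $f$ to irreducible cuspidal summands lie in $\cA$, so $f$ generates an irreducible unitary cuspidal representation $\pi$ of $\sG$. We record three properties of its local components.
\begin{enumerate}
\item[(a)] The component $\pi_\infty$ is an unramified twist of the Steinberg representation, since the affine Hecke algebra acts on $f$ by the sign character.
\item[(b)] At $t=\pm2$, the component has a nonzero vector fixed by a parahoric subgroup whose reductive quotient $(\sE^\theta)^0$ has type $C_4$. In particular it has Iwahori-fixed vectors and is not the Steinberg representation.
\item[(c)] No component is one-dimensional. Otherwise $f$ would be invariant under the adelic points of the simply connected cover, by strong approximation, and hence constant on panels.
\end{enumerate}

\subsection{The monodromy group}

V.~Lafforgue \cite[\S12]{Laf18} attaches to $\pi$ a semisimple parameter $\phi\colon\Gal_{k(t)}\to\hE\rtimes\Z/2\Z$, unramified outside $t=\pm2,\infty$ and compatible with the Satake isomorphism. If $\pi_v$ is a constituent of the principal series attached to a character $\psi$, then the semisimplification of $\phi$ at $v$ is the parameter of $\psi$; see \cite{GL17}, or \cite{LH23} together with \cite[Theorem I.9.6]{FS21}. By (a) and (b), this applies with $\psi$ unramified at the three bad places. So the restriction of $\phi$ to $\Gal_{k(z)}$ is an $\hE$-local system on $U_0:=\Gm-\{\pm1\}$ with unipotent local monodromy. Let $H\subset\hE$ be the Zariski closure of its image.

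The use of purity together with unitarity in the next proof is in the spirit of Ciubotaru and Harris \cite{CH23}.

\begin{lemma}\label{lem:pure}
This local system is pure of weight $0$ in every representation of $\hE$, and its monodromy at $z=0$ is regular unipotent.
\end{lemma}

\begin{proof}
By \cite{Laf02}, every irreducible lisse sheaf on $U_0$ is pure of some real weight with respect to our isomorphism $\Ql\simeq\C$. The grading by weights is compatible with tensor products. So there is a real cocharacter $\nu$ of the center of $H$ such that the hyperbolic part of $\phi(\Frob_x)$ is $q^\nu$ for $x\in U_0(k)$.

Let $N\in\Lie H$ be the monodromy operator at $z=0$. By \cite[1.8.4]{Del80}, the hyperbolic part of a Frobenius element at $0$ is $q^{\nu+h/2}$, where $h$ is the neutral element of an $\mathfrak{sl}_2$-triple for $N$ in $\Lie H$. By (a), we may conjugate so that $\nu+h/2=\varrho$. Then $N$ is a sum of nonzero root vectors for a set $M$ of simple roots. The element $h$ lies in the span of the corresponding coroots, and $\nu$ vanishes on $M$. Hence
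\[
\nu=\varrho-\varrho_M,
\]
where $\varrho_M$ is the half sum attached to $M$. We must show that $M$ is the set $\Delta$ of all simple roots.

Let $J\subset\Delta-M$ be the set of roots orthogonal to $M$, and put $M':=M\cup J$ and $\nu':=\varrho-\varrho_{M'}$. Then $\nu=\varrho_J+\nu'$, and $\langle\alpha,\nu\rangle\geq3/2$ for $\alpha\in\Delta-M'$. Fix $x\in U_0(k)$. The corresponding component of $\pi$ is a unitary spherical representation of the split group, with Satake parameter $cq^\nu$, where $c$ lies in the compact part of the dual torus. For real $u\geq1$, let $\Pi_u$ be the irreducible spherical representation with parameter $cq^{\varrho_J+u\nu'}$.

The representation $\Pi_u$ is the image of the long intertwining operator on a principal series. For a positive root outside the span of $M'$, the value on the parameter has absolute value greater than $q$, so the corresponding rank one operator is an isomorphism \cite{Cas80}. Thus $\Pi_u$ is fully induced from the Levi subgroup of $M'$, from a fixed representation twisted by the character $u\nu'$.

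Since $\Pi_1$ is Hermitian, some $w\in W$ fixes $c$ and sends $\nu$ to $-\nu$. As $\nu$ is dominant with stabilizer $W_M$, we have $w\in w_0W_M$, and $-w_0$ preserves $M$ and $J$. So $w$ sends both $\varrho_J$ and $\nu'$ to their negatives, and every $\Pi_u$ is Hermitian. In a continuous family of irreducible Hermitian representations the signature is constant. Hence every $\Pi_u$ is unitary. The Satake parameters of unitary representations are bounded, so $\nu'=0$ and $M'=\Delta$.

The Dynkin diagram is connected, so $M=\Delta$ or $M=\emptyset$. In the second case $\nu=\varrho$, and the matrix coefficients of $\Pi_1$ do not vanish at infinity. By the Howe--Moore theorem $\Pi_1$ is then one-dimensional, contrary to (c).
\end{proof}

\begin{lemma}\label{lem:F4}
The identity component $H^0$ is of type $F_4$.
\end{lemma}

\begin{proof}
A connected reductive subgroup of $\hE$ that contains a regular unipotent element is a principal $\PGL_2$, the subgroup $F_4$, or $\hE$ itself, up to conjugation \cite{SS97}.

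The automorphism $\sigma$ acts on $\sG$ and preserves $\cA$. At each split place it exchanges the two minuscule Hecke operators, which therefore have the same eigenvalue on $f$. By the Chebotarev density theorem, the $27$-dimensional representation of $\hE$ is self-dual on $H$. So $H\neq\hE$.

Suppose that $H^0=\PGL_2$, so that $H\subset\PGL_2\times Z(\hE)$. Assume first that the monodromy operator at $z=1$ or $z=-1$ is nonzero. A Frobenius element at that point scales it by $q$, and so has semisimple part conjugate to $q^\varrho\zeta$ with $\zeta$ central. The component $\pi_v$ at the place below is a constituent of the principal series of an unramified character $\psi$. We may identify $\psi$ with an element of the $\sigma$-fixed part of the dual torus, and this element is conjugate to $q^\varrho\zeta$. As $\varrho$ is regular and $\sigma$ fixes no nontrivial central element, $\psi$ is conjugate to $q^\varrho$ under the relative Weyl group $W^\sigma$. Thus $\pi_v$ lies in the principal series that contains the trivial representation. The only unitary constituents of that series are the trivial and Steinberg representations \cite{Cas81}. This contradicts (b) and (c).

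Hence the inertia groups at $t=\pm2$ have images of order $2$ under $\phi$. Since $\phi$ is tame, suitable generators of these two groups generate the image of the geometric fundamental group topologically. That image is therefore virtually abelian. But its Zariski closure contains a nontrivial unipotent element of $H^0$ and is normalized by $H^0$, so it contains $\PGL_2$. This is a contradiction.
\end{proof}

For the same reason, the geometric monodromy group contains $H^0$. Let $V$ be a $27$-dimensional irreducible representation of $\hE$. We have shown that on $U_0$ the sheaf $V\circ\phi$ is the sum of a sheaf of rank $1$ and a geometrically irreducible sheaf $\cV^{(q)}$ of rank $26$. Both are tame and pure of weight $0$, and the connected geometric monodromy group of $\cV^{(q)}$ is $F_4$.

\subsection{Passage to $\Q$}

The Hecke eigenvalues of $f$ are given by a construction defined over $\Z[1/6]$. Let $Y\to U_0$ be the scheme whose fiber at $x$ parametrizes the modifications at $x$ of the trivial $\sE$-bundle on $\PP^1$, of the minuscule type attached to $V$. The fibers are flag varieties of dimension $16$. For $y\in Y$ above $x$, modify the trivial bundle by $y$ at $x$ and by $\Theta y$ at $1/x$. The result is a $\Theta$-equivariant bundle with Borel reductions at $0$ and $\infty$.

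Let $Y^0\subset Y$ be the open set where this bundle is trivial and the two reductions are opposite. The trivializations that carry the reductions to $B^+$ and $B^-$ form a $T$-torsor over $Y^0$. On this torsor the equivariant structure defines a morphism $\delta$ to $T$, which is multiplied by $a^2$ under the action of $a\in T$. Extracting a square root of $\varrho(\delta)$ thus defines an \'etale double cover of $Y^0$. Let $\mathcal L$ be the associated sheaf of rank one, and let $\mathcal F^i$ be its $i$-th direct image with compact support on $U_0$. Evaluating the Hecke operator on $f$ at the identity, where $f=1$, gives
\begin{equation}\label{eq:trace}
\sum_i(-1)^i\Trace(\Frob_x\mid\mathcal F^i)=q^8\,\Trace(\Frob_x\mid V\circ\phi)\qquad(x\in U_0(\F_q)).
\end{equation}

Choose a nonempty open subset $U\subset U_{0,\Q}$ on which all $\mathcal F^i$ are lisse. Let $\cV_1,\dots,\cV_m$ be their distinct irreducible constituents on $U_{\Qbar}$, and let $n_j\in\Z$ be the multiplicity of $\cV_j$ in $\sum(-1)^i[\mathcal F^i]$.

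\begin{lemma}\label{lem:unique}
There is exactly one $j$ with $n_j\neq0$ and $\operatorname{rank}\cV_j>1$. For this $j$, the sheaf $\cV_j$ has rank $26$ and connected monodromy group $F_4$.
\end{lemma}

\begin{proof}
Fix a large prime $p$. The $\mathcal F^i$ are lisse on a model of $U$ over $\Z_p$ with \'etale complement in $\PP^1$, and hence tame. By specialization of the tame fundamental group, we may regard the $\cV_j$ as the constituents on $U_{\overline\F_p}$, with the same monodromy groups. Choose a power $q_0$ of $p$ such that each $\cV_j$ descends to a sheaf on $U_{\F_{q_0}}$ that is pure of weight $0$. For $q=q_0^n$, the left side of \eqref{eq:trace} equals
\[
\sum_jc_j(n)\,\Trace(\Frob_x\mid\cV_j),\qquad c_j(n)=\sum_\beta m_{j,\beta}\,\beta^n,
\]
where $\beta$ runs over finitely many nonzero complex numbers and the integers $m_{j,\beta}$ have sum $n_j$. Replacing $q_0$ by a power, we may assume that $q_0$, the $\beta$, and their complex conjugates generate a torsion-free group $\Lambda$. We view $c_j$ as an element of the integral domain $\Z[\Lambda]$. An element of this ring is determined by its values at all large $n$.

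Consider a bounded number of tame, geometrically irreducible sheaves on $U_{\F_q}$, of weight $0$ and bounded rank, no two of which are geometrically isomorphic. By \cite{Del80} and the Grothendieck--Ogg--Shafarevich formula, the Gram matrix of their trace functions on $U(\F_q)$ is $q\cdot\mathrm{Id}+O(\sqrt q)$. So these functions are linearly independent for large $q$.

Apply this to \eqref{eq:trace}. For each large $n$ there is exactly one $j$ with $\operatorname{rank}\cV_j>1$ and $c_j(n)\neq0$. For this $j$, the sheaf $\cV_j$ is geometrically isomorphic to $\cV^{(q)}$, and $|c_j(n)|=q^8$. Hence $c_jc_{j'}=0$ for any two distinct constituents of rank greater than $1$. So only one of these $c_j$ is nonzero, and it satisfies $c_j\bar c_j=[q_0^{16}]$. Summing coefficients gives $n_j^2=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:families} for $F_4$]
The $\mathcal F^i$ are defined over $\Q$, so the isomorphism class of the sheaf $\cV_j$ in Lemma~\ref{lem:unique} is fixed by $\Gal_\Q$. By Schur's lemma its projective representation extends to $\pi_1(U)\to\PGL_{26}(\Ql)$. The image normalizes the connected geometric monodromy group. We obtain a homomorphism $\eta\colon\pi_1(U)\to\Aut(F_4)=F_4$, which is dense on $\pi_1(U_{\Qbar})$.

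Some irreducible subquotient $\mathcal M$ of some $\mathcal F^i$ is geometrically a sum of copies of $\cV_j$. The Lie algebra of its geometric monodromy group is a subsheaf of $\mathcal M\otimes\mathcal M^\vee$, isomorphic to $\operatorname{Ad}\circ\eta$. The stalks of $\mathcal F^i$ at closed points are summands of the compactly supported cohomology of varieties. So the specializations of $\eta$ are motivic.
\end{proof}

\section{Reductive groups}\label{sec:reductive}

\subsection{Products}

\begin{lemma}\label{lem:product}
Assume $(*)$. Let $\Gamma$ act by pinned automorphisms on a simply connected semisimple group $D$, and let it act on a torus $Z$. Suppose that there is a dense motivic homomorphism $\Gal_K\to Z\rtimes\Gamma$ over $\Gamma$. Then there is a dense motivic homomorphism $\Gal_{KL}\to D\times Z$ whose projection to $D^{\ad}\times Z$ extends to a homomorphism $\Gal_K\to(D^{\ad}\times Z)\rtimes\Gamma$ over $\Gamma$.
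\end{lemma}

\begin{proof}
Write $D=D_1\times D_2$, where $D_2$ is the product of the factors of type $G_2$, $F_4$, and $E_8$. The groups $D_1$ and $Z$ have no nontrivial common quotient. So Proposition~\ref{prop:minuscule} and Goursat's lemma prove the assertion for $D_1\times Z$.

The group $D_2$ is adjoint, and $\Gamma$ acts on it by permuting the factors. Form the product of the curves $U$ of Proposition~\ref{prop:families}, one for each factor, and twist it by the $\Gamma$-torsor $KL/K$. The result $X$ is an open subset of an affine space over $K$. It carries a homomorphism $\pi_1(X)\to D_2\rtimes\Gamma$ which lifts $\Gal_K\to\Gamma$ and whose geometric image is dense in $D_2$. Combining it with the homomorphism already constructed gives a dense homomorphism
\[
\pi_1(X)\longrightarrow(D_1^{\ad}\times D_2\times Z)\rtimes\Gamma.
\]
Its image is a compact $\ell$-adic Lie group. By Serre's form of Hilbert's irreducibility theorem \cite[\S10.6]{Ser89}, the specialization at some point of $X(K)$ has the same image. On $\Gal_{KL}$, its components in the factors of $D_2$ are specializations of the families, and are therefore motivic.
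\end{proof}

\subsection{The connected case}

\begin{theorem}\label{thm:connected}
Let $K$ be a number field that contains a CM field, and let $K_0$ be its largest CM subfield. A connected reductive group $G$ over $\Ql$ is an $\ell$-adic motivic Galois group over $K$ if and only if
\[
\dim Z(G)\leq1+\tfrac12[K_0:\Q].
\]
\end{theorem}

\begin{proof}
For necessity, apply the description of motivic characters in \S\ref{sec:motivic} to the torus $G/[G,G]$. Conversely, if the bound holds, there is a dense motivic homomorphism from $\Gal_{K_0}$ to $Z:=Z(G)^0$. Let $D$ be the simply connected cover of $[G,G]$. Lemma~\ref{lem:product} with $\Gamma=1$ gives a dense motivic homomorphism from $\Gal_{K_0}$ to $D\times Z$, and hence to $G$. Since $G$ is connected, it remains dense on $\Gal_K$.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm:main}
Let $\ell$ be a prime, and let $G$ be a linear algebraic group over $\Ql$ whose identity component is reductive. Then $G$ is an $\ell$-adic motivic Galois group over some CM field.
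\end{theorem}

\begin{proof}
Put $\Gamma:=G/G^0$, $Z:=Z(G^0)^0$, and $A:=G^0/[G^0,G^0]$, and let $D$ be the simply connected cover of $[G^0,G^0]$. The group $\Gamma$ acts on $Z$ and $A$, and on $D$ by pinned automorphisms. Conjugation identifies $G/Z(G^0)$ with $D^{\ad}\rtimes\Gamma$. The class of $G/[G^0,G^0]$ in $H^2(\Gamma,A)$ is killed by $|\Gamma|$, so there is a homomorphism $G/[G^0,G^0]\to A\rtimes\Gamma$ that induces the $|\Gamma|$-th power on $A$ and the identity on $\Gamma$. Together these give an exact sequence
\begin{equation}\label{eq:isogeny}
1\longrightarrow C\longrightarrow G\longrightarrow(D^{\ad}\times A)\rtimes\Gamma\longrightarrow1,
\end{equation}
where $C$ is a finite subgroup of $Z(G^0)$.

Embed $\Gamma$ in a symmetric group $S_n$ with index at least $m:=\dim Z$. Choose a totally real Galois extension $L/\Q$ with group $S_n$ that does not contain $\sqrt2$. Put $F:=L^\Gamma$ and $K:=F(i)$. The infinity types of weight $0$ of $KL=L(i)$ span a free $\Q[\Gamma]$-module of rank $[F:\Q]\geq m$. So we can choose $m$ algebraic Hecke characters of $KL$ of weight $0$ whose $\Gamma$-conjugates have linearly independent infinity types. View them as a homomorphism $\Gal_{KL}\to Z$, induce it, and compose with the surjection $(z_\gamma)_\gamma\mapsto\prod_\gamma\gamma(z_\gamma)$. This gives a dense motivic homomorphism
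\[
\Gal_K\longrightarrow\Bigl(\prod_{\gamma\in\Gamma}Z\Bigr)\rtimes\Gamma\longrightarrow Z\rtimes\Gamma.
\]
Lemma~\ref{lem:product} now provides a motivic homomorphism $\rho_1\colon\Gal_{KL}\to D\times Z\to G^0$ whose image in the quotient \eqref{eq:isogeny} extends to a dense homomorphism $\rho_2\colon\Gal_K\to G/C$.

The obstruction to lifting $\rho_2$ to $G$ lies in $H^2(\Gal_K,C)$. Let $\Q_\infty$ be the $\widehat\Z$-extension of $\Q$. The field $K\Q_\infty$ is totally imaginary, and its local degrees at finite places are divisible by every integer. It therefore has cohomological dimension at most $1$ \cite[II.3.3]{Ser97}. So the obstruction vanishes over a finite subextension $K_1/K$, and $K_1$ is a CM field. Let $\rho\colon\Gal_{K_1}\to G$ be a lift.

The field $L(i)\cap\Q_\infty$ is totally real and abelian over $\Q$, so it lies in the quadratic subfield of $L$. The only quadratic subfield of $\Q_\infty$ is $\Q(\sqrt2)$, so the intersection is $\Q$. Hence $\Gal_{K_1}$ still surjects onto $\Gamma$, and $\rho_2$ is dense on $\Gal_{K_1}$. The Zariski closure of the image of $\rho$ thus has dimension $\dim G$ and meets every component, so $\rho$ is dense. Finally, $\rho$ and $\rho_1$ both lift $\rho_2$ and $C$ is finite, so they agree on an open subgroup. Therefore $\rho$ is motivic.
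\end{proof}

\subsection{Sato--Tate groups}

Let $V$ be a semisimple motivic representation, and fix an isomorphism $\Ql\simeq\C$. Consider the Zariski closure of the image of Galois on $V\oplus\Ql(1)$, and the subgroup of it that acts trivially on $\Ql(1)$. Following \cite[\S8.3]{Ser12}, the \emph{Sato--Tate group} of $V$ is a maximal compact subgroup of the complex points of this subgroup.

\begin{corollary}
Every compact Lie group is the Sato--Tate group of a motivic representation of weight $0$ over a CM field.
\end{corollary}

\begin{proof}
Let $G$ be the complexification of the given group, and let $\rho$ be the homomorphism constructed in the proof of Theorem~\ref{thm:main}. Every character of $G^0$ gives a Galois character of weight $0$. So no such character agrees with a nonzero power of the cyclotomic character on an open subgroup. Hence $\rho$ and the cyclotomic character are jointly dense in $G\times\Gm$, and it suffices to compose $\rho$ with a faithful representation.
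\end{proof}

\begin{remark}
Our results concern $\ell$-adic realizations. We do not show that the representations are cut out by algebraic cycles, we do not control their fields of coefficients, and we make no claim about equidistribution. In Theorem~\ref{thm:main} the field may depend on $G$ and on $\ell$. A version over a prescribed field would include the inverse Galois problem for finite groups over that field.
\end{remark}

\end{document}
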